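\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\g{\mathfrak{g}}
\def\z{\mathfrak{z}}
\def\dd{\mathfrak{d}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\leqs{\leqslant}
\def\geqs{\geqslant}
\DeclareMathOperator{\Vir}{Vir}
\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{theoab}{Theorem}
\numberwithin{equation}{section}

\title{Simplicity of the Virasoro enveloping algebra at nonzero central charge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the enveloping algebra of the Virasoro algebra becomes simple when the central
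charge is specialized to a nonzero number, as conjectured by Petukhov and Sierra. We also prove
a conjecture of Etingof and an analog of Bernstein's inequality. The simplicity theorem is
extended to Krichever--Novikov algebras, toroidal Lie algebras, $W_{1+\infty}$ and other
algebras of modes of Lie conformal superalgebras.
\end{abstract}

\maketitle

\centerline{\small{INTRODUCTION}}

\vspace{.1in}

Let $U_c$ be the enveloping algebra of the Virasoro algebra at central charge $c$. The algebra
$U_0$ has many two-sided ideals, for instance the annihilators of modules of tensor densities.
Petukhov and Sierra showed in \cite{PS} that the Poisson analog of $U_c$ has no nontrivial
Poisson ideals when $c \neq 0$, and they have conjectured that $U_c$ itself is then simple (see
\cite{FKK}). The corresponding statement for affine Kac--Moody algebras is a theorem of Biswal and
Sierra \cite{BS}. In the Virasoro case, Iyudu and Sierra proved that any proper quotient of $U_c$
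has polynomial growth \cite{IS}. Recently Feigin, Kanel-Belov and Khoroshkin reduced the conjecture
to another one, due to Etingof, which asserts that certain extensions of tensor modules do not
split \cite{FKK}.

\vspace{.1in}

In this note we prove both conjectures (Theorems~\ref{T:1}, \ref{T:2}). Our proof is effective,
and shows in addition that every nonzero finitely generated $U_c$-module with $c \neq 0$ has growth
of type $e^{\sqrt{n}}$ (Theorem~\ref{T:3}). We then give a simplicity criterion for Lie
superalgebras spanned by local fields on a variety of any dimension (Theorem~\ref{T:4}). For graded
Lie conformal superalgebras it leads to a necessary and sufficient condition (Theorem~\ref{T:5}).

The method has features in common with the work of Arbesfeld and Schiffmann on the deformed $W_{1+\infty}$
algebra \cite{AS}. They use a filtration which is detected by iterated commutators and has a
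commutative associated graded algebra. They encode elements of rank $r$ by symmetric polynomials in
$r$ variables, and they turn one identity into a whole family by means of the power sums. Similar
ingredients appear here with the PBW filtration of $U_c$. The outcome is a family of iterated commutators, indexed by
symmetric Laurent polynomials, which send an element of $U_c$ to a \textit{scalar}, namely a
residue of its leading term (Proposition~\ref{P:res}).

\vspace{.1in}

Section 1 contains the definitions, and Section 2 recalls the earlier results. The theorems are
stated in Section 3 and proved in Sections 4 and 5. The proofs do not depend on the results of
Section 2.

\vspace{.2in}

\section{Definitions}

\vspace{.1in}

\paragraph{\textbf{1.1. The Virasoro algebra.}} We work over $\C$, and we identify the vector field
$f\partial_z$ with the Laurent polynomial $f$. Thus $\Vir=\C[z^{\pm 1}] \oplus \C C$, where $C$ is
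central and
\begin{equation}\label{E:vir}
[f,g]=fg'-f'g+\tfrac{1}{12}\Res(f'''g)\,C.
\end{equation}
We set $e_k=z^{k+1}$, $W=\Vir/\C C$, $U=U(\Vir)$ and $U_c=U/(C-c)$ for $c \in \C$. The Lie algebra
$W$ acts on $U$ and on $U_c$ by commutators.

\vspace{.1in}

\paragraph{\textbf{1.2. Filtration and symbols.}} Let $\Lambda_s$ be the ring of symmetric Laurent
polynomials in $s$ variables. Put $\Delta_s=\prod_{i<j}(z_i-z_j)$, and let $\Res$ denote the
coefficient of $(z_1 \cdots z_s)^{-1}$. The ring $\Lambda_s$ is generated by the power sums
$p_k=\sum_i z_i^k$, $k \in \Z$. The pairing $(P,Q) \mapsto \Res(PQ)$ is nondegenerate on $\Lambda_s$.

Let $F_sU$ be the $\C[C]$-span of the products of at most $s$ elements of $\C[z^{\pm 1}]$. By the PBW
theorem, there is a $\C[C]$-linear surjection $\sigma_s : F_sU \to \Lambda_s[C]$ with kernel
$F_{s-1}U$ such that
$$\sigma_s(g_1 \cdots g_s)=\frac{1}{s!}\sum_{\tau \in \mathfrak{S}_s} g_{\tau(1)}(z_1) \cdots g_{\tau(s)}(z_s).$$
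The \textit{degree} of $u \neq 0$ is the least $s$ such that $u \in F_sU$. We use the same notation
for $U_c$. Then $F_sU_c/F_{s-1}U_c=\Lambda_s$ is the $W$-module $S^s(W)$, and for $s \geqs 1$ we
have an exact sequence of $W$-modules
\begin{equation}\label{E:ext}
0 \to \Lambda_{s-1} \to F_sU_c/F_{s-2}U_c \to \Lambda_s \to 0.
\end{equation}
The symmetrization map $S(\Vir) \to U$ identifies it with the extension of $S^s(W)$ by $S^{s-1}(W)$
defined by $c$ times the Virasoro cocycle.

\vspace{.1in}

\paragraph{\textbf{1.3. The Bernstein filtration.}} Let $B_n \subset U_c$ be the span of the monomials
$e_{k_1} \cdots e_{k_p}$ with $\sum_i (|k_i|+1) \leqs n$. Words of length at most $n$ in
$e_{\pm 1}, e_{\pm 2}$ belong to $B_{3n}$, and $B_n$ lies in the span of such words of length at
most $2n$. Hence $(B_n)$ may be used to measure growth. Since $B_n$ is spanned by the ordered
monomials that it contains, $\dim B_n$ is at most the number of pairs of partitions of total size
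$\leqs n$. So $\dim B_n \leqs e^{b\sqrt{n}}$ for some constant $b$.

\vspace{.1in}

\paragraph{\textbf{1.4. Systems of fields.}} Let $\g$ be a Lie superalgebra with center $\z$, and let
$C \in \z$ be even and nonzero. In this context all subspaces and ideals are $\Z/2$-graded, and the
sign rule is in force. For an even linear form $\chi$ on $\z$, let $U_\chi(\g)$ be the quotient of
$U(\g)$ by the relations $x=\chi(x)$, $x \in \z$. Its PBW filtration has associated graded algebra
$S(\g/\z)$.

Let $A \neq \C$ be a commutative $\C$-algebra which is a domain, and let $\dd$ be the kernel of the
product $A \otimes A \to A$. A \textit{field} is a linear map $a : A \to \g$. There are commuting
actions of $A$ and $\g$ on fields, given by
$$(fa)(g)=a(fg), \qquad (x \cdot a)(g)=[x,a(g)].$$
Two fields $a,b$ are \textit{local} if the map $f \otimes g \mapsto [a(f),b(g)]$ vanishes on a power of
$\dd$. For $A=\C[t^{\pm 1}]$ this is the usual notion of \cite{Kac}. A \textit{system of fields} is a
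space $\F$ of pairwise local fields, stable under $A$ and $\g$, whose values span $\g$. We call it
\textit{nondegenerate} if
\begin{enumerate}
\item[(N1)] $\F$ is a torsion-free $A$-module,
\item[(N2)] every nonzero subspace of $\F$ which is stable under $A$ and $\g$ contains a nonzero
field with values in $\C C$.
\end{enumerate}

\vspace{.1in}

\paragraph{\textbf{1.5. Three families of Lie algebras.}} Let $R$ be a Lie conformal superalgebra, with
translation operator $\partial$ and products $a_{(n)}b$, $n \geqs 0$ (see \cite{Kac}). Its algebra of
modes $\Lie(R)$ is the quotient of $R \otimes \C[t^{\pm 1}]$ by the span of the elements
$\partial a \otimes f+a \otimes f'$. Writing $a[f]$ for the class of $a \otimes f$, we have
\begin{equation}\label{E:modes}
\big[b[h],a[f]\big]=\sum_{n \geqs 0} \frac{1}{n!}\,(b_{(n)}a)[h^{(n)}f].
\end{equation}
The map $a \mapsto a[t^{-1}]$ is injective. Indeed, it has a left inverse which sends $a[t^{-1-n}]$ to
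$\partial^n a/n!$ and $a[t^n]$ to $0$, for $n \geqs 0$. We say that $R$ is \textit{graded} if
$R=\bigoplus_{d} R_d$, where the weights $d$ are nonnegative real numbers,
$\partial R_d \subseteq R_{d+1}$ and $(R_d)_{(n)}R_e \subseteq R_{d+e-n-1}$.

Next, let $X$ be a smooth connected affine curve and let $\gamma \in H_1(X,\C)$. An algebraic
projective connection $\rho$ on $X$ defines an operator $L$ from vector fields to quadratic
differentials, given in a local coordinate by $L\xi=\xi'''+2\rho\xi'+\rho'\xi$. The
\textit{Krichever--Novikov algebra} $\Vir(X,\gamma)$ is the central extension of $\Vect(X)$ by the
cocycle $(\xi,\eta) \mapsto \oint_\gamma \eta\, L\xi$ (see \cite{KN}, \cite{Sch}).

Finally, let $\mathfrak{s}$ be a finite-dimensional simple Lie algebra with Killing form $(\;,\,)$. Let
$\theta=\sum_i c_it_i\partial_{t_i}$ with $c_i \in \C$, and let $\CT$ denote the constant term. The
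\textit{toroidal algebra} $\mathfrak{s}_\theta$ is the central extension of
$\mathfrak{s} \otimes \C[t_1^{\pm 1}, \ldots, t_n^{\pm 1}]$ by the cocycle
$(xf,yg) \mapsto (x,y)\CT(\theta(f)g)$.

\vspace{.2in}

\section{Link to Poisson ideals, growth and tensor modules}

\vspace{.1in}

\paragraph{\textbf{2.1. Poisson ideals.}} The semiclassical form of the conjecture is proved in \cite{PS}.

\begin{theoab} The Poisson algebra $S(\Vir)/(C-c)$ is Poisson simple if and only if $c \neq 0$.
\end{theoab}

This does not settle the case of $U_c$. The associated graded algebra of $U_c$ is $S(W)$ for every
$c$, so the central charge is lost in passing to it.

\vspace{.1in}

\paragraph{\textbf{2.2. Growth.}} The first statement below is proved in \cite{IS}, where it is used to
compute the annihilators of Verma modules. The second is proved in \cite{BS}.

\begin{theoab} (i) For any $c$, the quotient of $U_c$ by a nonzero two-sided ideal has finite
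Gelfand--Kirillov dimension.\\
(ii) The enveloping algebra of an affine Kac--Moody algebra at a nonzero level is simple.
\end{theoab}

\vspace{.1in}

\paragraph{\textbf{2.3. Tensor modules.}} The following is proved in \cite{FKK}.

\begin{theoab} Every nonzero $W$-submodule of $\Lambda_s$ contains $\Delta_s^{2d}\Lambda_s$ for some $d$.
\end{theoab}

Etingof's conjecture, recorded in \cite{FKK}, states that for $c \neq 0$ the extension (\ref{E:ext})
does not split over any of the submodules $\Delta_s^{2d}\Lambda_s$. It is shown there that this
implies the simplicity of $U_c$.

Two of our tools have antecedents in this theory. The operators $T(H)$ of Section 4 with
$H=(w_1-w_2)^m w_1^aw_2^b$ are the differentiators of Billig and Futorny \cite{BF}. Operators
divisible by the differences of the variables are the main tool of \cite{FKK}, where they are used at
$c=0$ to multiply by symmetric polynomials.

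\vspace{.2in}

\section{Simplicity theorems}

\vspace{.1in}

\paragraph{\textbf{3.1. The Virasoro algebra.}} Our first result settles the conjecture of Petukhov and
Sierra.

\begin{theo}\label{T:1} Let $c \neq 0$. Every nonzero $W$-submodule of $U_c$ contains $1$. In particular,
$U_c$ is a simple algebra. Moreover, every two-sided ideal of $U[C^{-1}]$ is generated by its
intersection with $\C[C^{\pm 1}]$.
\end{theo}

Thus every nonzero $\Vir$-module of central charge $c \neq 0$ has annihilator $(C-c)$. This applies
for instance to the irreducible modules of the minimal models with $c \neq 0$. The next result contains
Etingof's conjecture.

\begin{theo}\label{T:2} Let $c \neq 0$ and $s \geqs 1$. The extension (\ref{E:ext}) does not split over any
nonzero submodule of $\Lambda_s$.
\end{theo}

Here is the analog of Bernstein's inequality.

\begin{theo}\label{T:3} Let $c \neq 0$, and let $v$ be a nonzero vector in a $U_c$-module. Then
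$$\dim \big(B_{18r^2}\, v\big) \geqs 2^{r/2} \qquad \forall\; r \geqs 1.$$
\end{theo}

By \textbf{1.3}, every nonzero finitely generated $U_c$-module therefore has growth of type
$e^{\sqrt{n}}$, like $U_c$ itself. In particular, its Gelfand--Kirillov dimension is infinite.

\vspace{.1in}

\paragraph{\textbf{3.2. Lie superalgebras of local fields.}} Let $\g, \z, C$ be as in \textbf{1.4}.

\begin{theo}\label{T:4} Assume that $\g$ has a nondegenerate system of fields, and that $\chi(C) \neq 0$.
Then every nonzero subspace of $U_\chi(\g)$ which is stable under $\ad \g$ contains $1$. In particular,
$U_\chi(\g)$ is a simple superalgebra.
\end{theo}

\begin{theo}\label{T:5} Let $R$ be a graded Lie conformal superalgebra whose center is spanned by a
nonzero even element $K \in R_0$. Put $\g=\Lie(R)$ and $C=K[t^{-1}]$. The following are equivalent:\\
(i) every nonzero ideal of $R$ contains $K$,\\
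(ii) $U_\chi(\g)$ is simple for all $\chi$ such that $\chi(C) \neq 0$.
\end{theo}

\begin{cor}\label{C:1} The superalgebra $U_\chi(\g)$ is simple for all $\chi$ with $\chi(C) \neq 0$ in each of
the following cases:\\
(a) $\g=\Lie(R)$, where $R$ is graded and is a nonsplit extension of a simple nonabelian Lie conformal
superalgebra by a central line $\C K \subseteq R_0$, with $K$ even,\\
(b) $\g=\Vir(X,\gamma)$ with $\gamma \neq 0$,\\
(c) $\g=\mathfrak{s}_\theta$ with $\theta \neq 0$.
\end{cor}

Case (a) includes the Neveu--Schwarz algebra and its $N=2$ and $N=4$ analogs. It also includes
$W_{1+\infty}$, which comes from the simple conformal algebra $gc_1$ (see \cite{Kac}). Case (c) with
$n=1$ is the untwisted derived affine algebra, for which the result is due to \cite{BS}.

\vspace{.2in}

\section{Proof of Theorems~\ref{T:1}, \ref{T:2} and \ref{T:3}}

\vspace{.1in}

\paragraph{\textbf{4.1.}} To $H \in \C[w_1^{\pm 1}, \ldots, w_m^{\pm 1}]$ we attach an operator $T(H)$ on $U$,
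depending linearly on $H$, by the rule
$$T\big(f_1(w_1) \cdots f_m(w_m)\big)=\ad(f_1) \circ \cdots \circ \ad(f_m).$$
These operators are $\C[C]$-linear. They descend to $U_c$ and preserve all $W$-submodules. We first
compute their effect on a generator.

\begin{lem}\label{L:1} Let $g \in \C[z^{\pm 1}] \subset \Vir$ and $H=\Delta_m^4H_0$, where $H_0$ is any Laurent
polynomial. If $m \geqs 3$ then $T(H)g=0$. If $m=2$ then
$$T(H)g=2\Res\big(H_0(z,z)g(z)\big)\,C.$$
\end{lem}

\begin{proof} Let $g_1$ be the component of $[f_2,[\ldots,[f_m,g]\ldots]]$ in $\C[z^{\pm 1}]$. It is a linear
combination, with constant coefficients, of products $f_2^{(i_2)} \cdots f_m^{(i_m)}g^{(j)}$ with
$i_2+\cdots+i_m+j=m-1$. As $C$ is central,
$$[f_1,[f_2,[\ldots,[f_m,g]\ldots]]]=f_1g_1'-f_1'g_1+\tfrac{1}{12}\Res(f_1'''g_1)\,C.$$
Hence $T(H)g$ depends only on the restrictions of the partial derivatives of $H$ to the diagonal
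$w_1=\cdots=w_m=z$. Its component in $\C[z^{\pm 1}]$ involves derivatives of order $\leqs m$, and the
coefficient of $C$ involves derivatives of order $\leqs m+2$.

Now $\Delta_m^4$ vanishes to order $2m(m-1)$ on the diagonal. This exceeds $m+2$ when $m \geqs 3$. When
$m=2$ only the coefficient of $C$ survives. It is the residue of the restriction to the diagonal of
$$\tfrac{1}{12}\big(\partial_{w_1}^3H \cdot g'-\partial_{w_1}^3\partial_{w_2}H \cdot g\big).$$
The first term restricts to $0$, and $\partial_{w_1}^3\partial_{w_2}H$ restricts to $-24H_0(z,z)$.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{4.2.}} Let $u=g_1 \cdots g_t$ with $g_j \in \C[z^{\pm 1}]$. By the Leibniz rule,
$T(H)u=\sum_\phi T_\phi(H)$, where $\phi$ runs over all maps $\{1,\ldots,m\} \to \{1,\ldots,t\}$ and
$T_\phi$ is the linear map given by
$$T_\phi\big(f_1(w_1) \cdots f_m(w_m)\big)=\prod_{j=1}^t \Big(\prod_{a \in \phi^{-1}(j)} \ad(f_a)\Big)(g_j).$$
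Both products are taken in increasing order.

Assume now that $H=\Delta_m^4h$ with $h \in \Lambda_m$. For any set $S$ of variables, $H$ is a sum of
products $H'H''$, where $H'$ is a multiple of the fourth power of the Vandermonde polynomial in the
variables of $S$, and $H''$ involves only the other variables. So Lemma~\ref{L:1} applies to each fiber
of $\phi$ separately, and gives two rules.
\begin{enumerate}
\item[(R1)] If a fiber of $\phi$ has three elements or more, then $T_\phi(H)=0$.
\item[(R2)] If $\phi^{-1}(j)=\{a,b\}$, then the $j$th factor is removed. In its place one divides $H$ by
$(w_a-w_b)^4$, sets $w_a=w_b=z$, multiplies by $2Cg_j(z)$ and takes the residue in $z$.
\end{enumerate}
For $h \in \Lambda_{2s}$ put $\bar{h}=h(z_1,z_1,z_2,z_2,\ldots,z_s,z_s) \in \Lambda_s$.

\begin{prop}\label{P:res} For $s \geqs 1$, $h \in \Lambda_{2s}$ and $u \in F_sU$ we have
\begin{equation}\label{E:res}
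T(\Delta_{2s}^4h)\,u=(2s)!\;C^s\,\Res\big(\Delta_s^{16}\,\bar{h}\,\sigma_s(u)\big).
\end{equation}
\end{prop}

\begin{proof} We may assume that $u=g_1 \cdots g_t$ with $t \leqs s$. If $t<s$, then both sides vanish: either
$u=1$, or every $\phi$ has a fiber with at least three elements. Let $t=s$. By (R1), only the
$(2s)!/2^s$ maps all of whose fibers have two elements contribute. Each pair of distinct fibers accounts
for four factors of $\Delta_{2s}$. By (R2) and the symmetry of $h$, each of these maps therefore
contributes
$$(2C)^s\Res\big(\Delta_s^{16}\,\bar{h}\;g_1(z_1) \cdots g_s(z_s)\big).$$
Since $\Delta_s^{16}\bar{h}$ is symmetric, we may replace $g_1(z_1) \cdots g_s(z_s)$ by $\sigma_s(u)$.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{4.3.}} The homomorphism $h \mapsto \bar{h}$ sends $p_k$ to $2p_k$, so it maps $\Lambda_{2s}$ onto
$\Lambda_s$. Let $c \neq 0$ and let $u \in U_c$ have degree $s \geqs 1$. Then $\Delta_s^{16}\sigma_s(u)$ is a
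nonzero element of $\Lambda_s$. As the residue pairing is nondegenerate, there exists $h$ for which the
right-hand side of (\ref{E:res}) is a nonzero scalar. Hence the $W$-submodule generated by $u$ contains
$1$. This is also clear if $s=0$. Two-sided ideals are $W$-submodules, so $U_c$ is simple.

Next, let $J$ be a two-sided ideal of $U[C^{-1}]$ and put $\mathfrak{a}=J \cap \C[C^{\pm 1}]$. We show by
induction on the degree $s$ that any nonzero $u \in J$ lies in $\mathfrak{a}U[C^{-1}]$. The case $s=0$ is
clear. For $s \geqs 1$, formula (\ref{E:res}) shows that all the coefficients of $\Delta_s^{16}\sigma_s(u)$
belong to $\mathfrak{a}$. Multiplication by $\Delta_s^{16}$ is injective on
$\Lambda_s \otimes (\C[C^{\pm 1}]/\mathfrak{a})$, so the same holds for the coefficients of $\sigma_s(u)$. We may
thus lower the degree of $u$ by subtracting an element of $\mathfrak{a}U[C^{-1}] \subseteq J$.
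Theorem~\ref{T:1} is proved. \qed

\vspace{.1in}

We remark that for $c \neq 0$ the space $F_{s-1}U_c$ is exactly the common kernel of the operators
$T(\Delta_{2s}^4h)$, $h \in \Lambda_{2s}$. Indeed, an element of this kernel is also killed by
$T(\Delta_{2t}^4h)$ for all $t \geqs s$ and $h \in \Lambda_{2t}$, so its degree cannot be $t$. This is the
counterpart of the description of the order filtration in \cite[Sec. 1.3]{AS}.

\vspace{.1in}

\paragraph{\textbf{4.4.}} We turn to Theorem~\ref{T:2}. Let $E=F_sU_c/F_{s-2}U_c$ and take $H=\Delta_{s+1}^4h$ with
$h \in \Lambda_{s+1}$. Let $u=g_1 \cdots g_t$ with $t \leqs s$. If $T_\phi(H) \neq 0$, then by (R1) at least
$s+1-t$ fibers of $\phi$ have two elements. By (R2) we get $T_\phi(H) \in F_{2t-s-1}U_c$. So the
endomorphism $T(H)$ of $E$ kills $\Lambda_{s-1}$ and has its image in $\Lambda_{s-1}$. Let
$\theta_h : \Lambda_s \to \Lambda_{s-1}$ be the induced map.

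For $t=s$, only the maps $\phi$ with exactly one fiber of size two contribute to $\theta_h$. These are the
$s(s+1)!/2$ surjections. The bracket of $W$ is the restriction of $(\partial_z-\partial_w)(f(w)g(z))$ to
$w=z$. Using (R2) and the symmetry of $H$, we obtain for $P \in \Lambda_s$
\begin{equation}\label{E:theta}
\theta_h(P)(z_2,\ldots,z_s)=s\,(s+1)!\;c\;\Res_z\Big[\prod_{i=2}^s(\partial_{z_i}-\partial_{w_i})
\big(H_1 \cdot P(z,z_2,\ldots,z_s)\big)\Big]_{w_i=z_i},
\end{equation}
where
$$H_1=h(z,z,w_2,\ldots,w_s)\,\Delta_{s-1}(w_2,\ldots,w_s)^4\prod_{i=2}^s(z-w_i)^8.$$

Let $P \neq 0$. Choose distinct points $x_2,\ldots,x_s \in \C^*$ such that $P(z,x_2,\ldots,x_s)$ is a nonzero
Laurent polynomial in $z$. Put $f(w)=\prod_{i=2}^s(w-x_i)$, and for $k \in \Z$ take
$$h=\Big(\sum_{a=1}^{s+1} w_a^kf(w_a)\Big)\prod_{a=1}^{s+1} f(w_a).$$
We evaluate (\ref{E:theta}) at $z_i=x_i$. The polynomial $H_1$ contains the factor
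$f(w_2) \cdots f(w_s)$, and $f(x_i)=0$. So the only term which survives is the one where each
$\partial_{w_i}$ falls on $f(w_i)$ in this factor. It follows that
$$\theta_h(P)(x_2,\ldots,x_s)=\lambda\,\Res\big(z^kf(z)^{11}P(z,x_2,\ldots,x_s)\big),$$
where
$$\lambda=2(-1)^{s-1}s\,(s+1)!\;c\;\Delta_{s-1}(x_2,\ldots,x_s)^4\prod_{i=2}^s f'(x_i) \neq 0.$$
Hence $\theta_h(P) \neq 0$ for a suitable $k$.

A splitting over a nonzero submodule of $\Lambda_s$ would give a nonzero submodule $N \subset E$ with
$N \cap \Lambda_{s-1}=0$. A nonzero element of $N$ has a nonzero image $P$ in $\Lambda_s$, and
$\theta_h(P) \in N \cap \Lambda_{s-1}$ for all $h$. This is a contradiction, and Theorem~\ref{T:2} is proved.
\qed

\vspace{.1in}

\paragraph{\textbf{4.5.}} For Theorem~\ref{T:3} we combine (\ref{E:res}) with Joseph's argument for the classical
Bernstein inequality (see \cite[Ch. 9]{Cou}). Let $V_r \subset U_c$ be the span of the monomials
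$e_{k_1} \cdots e_{k_s}$ with $s \geqs 0$ and $0 \leqs k_1<\cdots<k_s<r$. Then $\dim V_r=2^r$ and
$V_r \subseteq B_{r^2}$.

\begin{lem}\label{L:2} If $u \in V_r$ is nonzero, then $1 \in B_{17r^2}\,u\,B_{17r^2}$.
\end{lem}

\begin{proof} Let $s \leqs r$ be the degree of $u$. We may assume that $s \geqs 1$. Then
$\Delta_s^{16}\sigma_s(u)$ is a nonzero symmetric polynomial of total degree at most $8s(s-1)+r^2$. Choose a
monomial $z^\alpha$ which occurs in it. Let $Q \in \Lambda_s$ be the orbit sum of
$z^{-\alpha}(z_1 \cdots z_s)^{-1}$, so that $\Res(\Delta_s^{16}Q\,\sigma_s(u)) \neq 0$.

The element $Q$ is a polynomial in $p_{-1},p_{-2},\ldots$, homogeneous of degree $d=|\alpha|+s \leqs 9r^2$ in
the $z_i^{-1}$. Replacing each $p_{-k}$ by $p_{-k}/2$, we get $h \in \Lambda_{2s}$ with $\bar{h}=Q$, which is a
homogeneous polynomial of degree $d$ in the $w_a^{-1}$. By (\ref{E:res}), $T(\Delta_{2s}^4h)u$ is a nonzero
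scalar.

The polynomial $\Delta_{2s}^4$ has degree $8s^2-4s$. So any monomial $w^\beta$ of $\Delta_{2s}^4h$ satisfies
$$\sum_{a=1}^{2s}\big(|\beta_a-1|+1\big) \leqs 4s+\sum_{a=1}^{2s}|\beta_a| \leqs 8s^2+d \leqs 17r^2.$$
Thus $T(w^\beta)u=\ad(e_{\beta_1-1}) \cdots \ad(e_{\beta_{2s}-1})u$ belongs to $B_{17r^2}\,u\,B_{17r^2}$.
\end{proof}

By Lemma~\ref{L:2}, a nonzero element of $V_r$ cannot annihilate $B_{17r^2}v$. Hence $V_r$ embeds in
$\mathrm{Hom}(B_{17r^2}v,B_{18r^2}v)$, and $2^r \leqs (\dim B_{18r^2}v)^2$. Theorem~\ref{T:3} is proved. \qed

\vspace{.2in}

\section{Proof of Theorems~\ref{T:4} and \ref{T:5}}

\vspace{.1in}

\paragraph{\textbf{5.1.}} Let $\F$ be a nondegenerate system of fields, and let $J \subseteq U_\chi(\g)$ be a nonzero
subspace stable under $\ad \g$. Choose a nonzero $u \in J$ of definite parity, and let $r$ be its degree for
the PBW filtration. If $r=0$ there is nothing to prove, so we assume that $r \geqs 1$. No closed formula like
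(\ref{E:res}) is available in general. Instead, we will show that $J$ allows us to act on $r$ fields one at
a time, provided that we stay away from the diagonals.

In a tensor power of $A$, let $\dd_{ij}$ be the ideal generated by $\dd$ placed in the factors $i,j$. Put
$I=\prod_{i<j}\dd_{ij} \subseteq A^{\otimes r}$, with $I=A$ if $r=1$. As $\C$ is algebraically closed,
$A^{\otimes r}$ is a domain. As $A \neq \C$, the ideal $I$ is nonzero. Define
$$\pi : \F^{\otimes r} \to U_\chi(\g), \qquad \pi(a_1 \otimes \cdots \otimes a_r)=a_1(1) \cdots a_r(1),$$
$$\N=\big\{\Phi \in \F^{\otimes r} \;|\; \pi(I^m\Phi) \subseteq J \text{ for some } m\big\}.$$
Clearly $\N$ is an $A^{\otimes r}$-submodule of $\F^{\otimes r}$.

\begin{lem}\label{L:3} We have $\N \neq 0$.
\end{lem}

\begin{proof} For $a \in \F$ and $x \in \g$, let $\alpha_a(x)$ be the field $f \mapsto [a(f),x]$. It belongs to
$\F$, since $\F$ is stable under $\g$. The values of $\F$ span $\g$, so the common kernel of the maps
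$\alpha_a$ is $\z$. Hence the maps $\alpha_{a_1} \otimes \cdots \otimes \alpha_{a_r}$ have no common kernel on
$(\g/\z)^{\otimes r}$.

Write $u$ as a sum of monomials $x_1 \cdots x_t$ with $t \leqs r$. Let $P \in (\g/\z)^{\otimes r}$ be the sum, over
the monomials of length $r$, of the supersymmetrized tensors
$\sum_{\tau \in \mathfrak{S}_r} \pm\, x_{\tau(1)} \otimes \cdots \otimes x_{\tau(r)}$. By the PBW theorem,
$P \neq 0$. Choose fields $a_i$ of definite parity such that
$\Phi=(\alpha_{a_1} \otimes \cdots \otimes \alpha_{a_r})(P)$ is nonzero. Let $\Theta : A^{\otimes r} \to J$ be the
linear map
$$\Theta(f_1 \otimes \cdots \otimes f_r)=\ad(a_1(f_1)) \cdots \ad(a_r(f_r))\,u.$$
We claim that $\Theta(G)=\pi(G\Phi)$ for all $G \in I^m$, if $m$ is large. This implies that $\Phi \in \N$.

As in \textbf{4.2}, each monomial $x_1 \cdots x_t$ contributes one term to $\Theta$ for each map
$\phi : \{1,\ldots,r\} \to \{1,\ldots,t\}$. Suppose that a fiber $\phi^{-1}(k)$ has at least two elements, and
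let $i<j$ be the two largest. The corresponding term depends on $f_i$ and $f_j$ only through
$[a_i(f_i),[a_j(f_j),x_k]]$. As $a_i$ and $\alpha_{a_j}(x_k)$ are local, this term vanishes on a power of
$\dd_{ij}$, hence on a power of $I$.

We are left with the monomials of length $r$ and the bijections $\phi$. Each of these terms is, up to sign, the
product of the elements $\alpha_{a_i}(x_{\phi(i)})(f_i)$ in some order. The fields $\alpha_{a_i}(x_k)$ are
pairwise local, so on a high power of $I$ these elements supercommute. Arranging them by increasing $i$ and
summing, we get $\pi(G\Phi)$.
\end{proof}

\vspace{.1in}

\paragraph{\textbf{5.2.}} For $x \in \g$, let $x^{(i)}$ denote the action of $x$ on the $i$th factor of
$\F^{\otimes r}$.

\begin{lem}\label{L:4} The space $\N$ is stable under all the operators $x^{(i)}$.
\end{lem}

\begin{proof} Suppose that $\pi(I^m\Phi) \subseteq J$. We may write $x=a(1)$ with $a \in \F$. Number the factors of
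$A \otimes A^{\otimes r}$ by $0,\ldots,r$, and define linear maps on this algebra by
$$\beta_j(f \otimes G)=\pi\big(a(f)^{(j)}\,G\Phi\big), \qquad j=1,\ldots,r.$$
By locality, there is an integer $n$ such that $\beta_j$ vanishes on $\dd_{0j}^n$ for all $j$. Moreover
$\sum_j \beta_j(f \otimes G)=[a(f),\pi(G\Phi)]$, so $\sum_j \beta_j$ maps $A \otimes I^m$ to $J$.

For $j \neq i$ we have $\dd_{ij} \subseteq \dd_{0i}+\dd_{0j}$, and thus
$\dd_{ij}^{2n} \subseteq \dd_{0i}^n+\dd_{0j}^n$. Therefore
$$1 \otimes I^{2n} \subseteq \dd_{0i}^n+\prod_{j \neq i}\dd_{0j}^n.$$
Let $G \in I^m$ and $G' \in I^{2n}$. Write $1 \otimes G'=\epsilon'+\epsilon$ with $\epsilon' \in \dd_{0i}^n$ and
$\epsilon \in \prod_{j \neq i}\dd_{0j}^n$. Then
$$\pi\big(G'G\,x^{(i)}\Phi\big)=\beta_i(1 \otimes G'G)=\beta_i\big(\epsilon\,(1 \otimes G)\big)
=\sum_{j=1}^r\beta_j\big(\epsilon\,(1 \otimes G)\big) \in J.$$
Hence $\pi(I^{m+2n}x^{(i)}\Phi) \subseteq J$.
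\end{proof}

\vspace{.1in}

\paragraph{\textbf{5.3.}} Let $\mathcal{Z} \subseteq \F$ be the space of fields with values in $\C C$. It is stable under
$A$ and $\g$. We claim that $\N$ contains a nonzero element of $\mathcal{Z}^{\otimes r}$.

Start with a nonzero $\Phi \in \N$ of definite parity, and fix $i$. Write $\Phi=\sum_l b_l \otimes v_l$, where the
$b_l \in \F$ stand in the $i$th factor and the $v_l$ are linearly independent homogeneous tensors in the other
factors. If some $b_l$ is not in $\mathcal{Z}$, then by (N2) an element of $U(\g) \otimes A$ sends it to a
nonzero element of $\mathcal{Z}$. Apply this element to the $i$th factor of $\Phi$. The new tensor is nonzero,
it lies in $\N$ by Lemma~\ref{L:4}, and it has fewer components outside $\mathcal{Z}$. After finitely many steps
all the $b_l$ lie in $\mathcal{Z}$. Doing this for $i=1,\ldots,r$ in turn proves the claim.

So let $\Phi \in \mathcal{Z}^{\otimes r}$ be nonzero, with $\pi(I^m\Phi) \subseteq J$. We view $\mathcal{Z}$ as a space of
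linear forms on $A$, and $\Phi$ as a linear form on $A^{\otimes r}$. Then $\pi(G\Phi)$ is the scalar
$\chi(C)^r\Phi(G)$. By (N1), $\mathcal{Z}$ embeds in a vector space over the fraction field $Q$ of $A$. Hence
$\mathcal{Z}^{\otimes r}$ embeds in a free module over $Q^{\otimes r}$, which is a localization of the domain
$A^{\otimes r}$. In particular $I^m\Phi \neq 0$, which means that $\Phi(G) \neq 0$ for some $G \in I^m$. Thus $J$
contains a nonzero scalar. Theorem~\ref{T:4} is proved. \qed

\vspace{.1in}

\paragraph{\textbf{5.4.}} We now prove Theorem~\ref{T:5}. Put $A=\C[t^{\pm 1}]$. The center of $R$ is stable under
$\partial$, so $\partial K=0$ for reasons of weight. Hence $K[f]=\Res(f)C$, and $C \neq 0$ by \textbf{1.5}. Let $\iota$
be the map which sends $a \otimes f \in R \otimes A$ to the field $g \mapsto a[fg]$. By (\ref{E:modes}), its image
$\F$ is a system of fields. The same formula gives
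\begin{equation}\label{E:bn}
\sum_{j=0}^n \binom{n}{j}(-t)^{n-j}\,\big(b[t^j] \cdot \iota(a \otimes f)\big)=\iota(b_{(n)}a \otimes f).
\end{equation}
Let $\mathcal{B}$ be the unital algebra of operators on $R$ generated by all the $b_{(n)}$. By (\ref{E:bn}), if a
subspace of $\F$ is stable under $A$ and $\g$, then its preimage in $R \otimes A$ is stable under $\mathcal{B}$.

Assume (i). We claim that $K \in \mathcal{B}a$ for every nonzero $a \in R$ of definite parity. First let $a \in R_d$.
The ideal generated by $a$ is $\C[\partial]\mathcal{B}a$. As there are no negative weights, its component of weight
zero lies in $\mathcal{B}a$. So $K=Ta$ for some $T \in \mathcal{B}$ of weight $-d$. For a general $a$, choose such a $T$
for the component of $a$ of largest weight. This operator kills the other components, and the claim follows.

Arguing on components as in \textbf{5.3}, we deduce that every nonzero $\mathcal{B}$-stable subspace of
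$R \otimes A$ contains a nonzero element of $K \otimes A$. The map $\iota$ is injective on $K \otimes A$, and its
kernel is $\mathcal{B}$-stable, so it is injective. Thus $\F \simeq R \otimes A$ satisfies (N1) and (N2), and (ii)
follows from Theorem~\ref{T:4}.

Conversely, let $R'$ be a nonzero ideal of $R$ which does not contain $K$. Let $\mathfrak{k}$ be the kernel of
$\g \to \Lie(R/R')$. By \textbf{1.5} applied to $R/R'$, we have $C \notin \mathfrak{k}$. The ideal $R'$ is not central, so
$b_{(n)}a \neq 0$ for some $a \in R'$, $b \in R$ and $n \geqs 0$. By (\ref{E:bn}), the nonzero element
$(b_{(n)}a)[t^{-1}]$ belongs to $[\g,\mathfrak{k}]$. Hence $\mathfrak{k} \not\subseteq \z$, and $\mathfrak{k}$ generates a
nonzero ideal of $U_\chi(\g)$ for any $\chi$. Choose $\chi$ vanishing on $\mathfrak{k} \cap \z$, with $\chi(C)=1$. This
ideal is then proper, by the PBW theorem for $\g/\mathfrak{k}$. So (ii) fails. Theorem~\ref{T:5} is proved. \qed

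\vspace{.1in}

\paragraph{\textbf{5.5.}} It remains to prove Corollary~\ref{C:1}. In case (a) the center of $R$ is $\C K$. A nonzero
ideal not containing $K$ would map isomorphically onto $R/\C K$, and would split the extension. So
Theorem~\ref{T:5} applies.

In case (b), let $A=\mathcal{O}(X)$. Let $\F$ be the space of fields
$$a(g)=D(g)+\Big(\oint_\gamma g\,\omega\Big)C,$$
where $D : A \to \Vect(X)$ is a differential operator and $\omega \in \Omega^1(X)$. Integration by parts shows that
$\F$ is stable under $\g$. Its fields are pairwise local, because the bracket of $\Vect(X)$ and the integrand of
the cocycle are bidifferential operators.

Consider the forms $\omega$ such that $\oint_\gamma g\,\omega=0$ for all $g$. They make up an $A$-submodule of
$\Omega^1(X)$ which is stable under Lie derivatives. A suitable Lie derivative lowers the order of a zero, so
this submodule is either $0$ or $\Omega^1(X)$. The latter is impossible, as $\gamma \neq 0$ and algebraic forms span
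$H^1(X,\C)$. So the field $a$ determines the pair $(D,\omega)$, the values of $\F$ span $\g$, and (N1) holds.

To check (N2), suppose that $D \neq 0$ has order $n$. Choose a nonconstant $\varphi \in A$ and a nonzero
$\xi \in \Vect(X)$, and form the field
$$a'=\sum_{j=0}^{n+3}\binom{n+3}{j}(-\varphi)^{n+3-j}\,\big((\varphi^j\xi) \cdot a\big).$$
In a local coordinate, $a'(g)$ is obtained by applying the bilinear map $(\eta,f) \mapsto [\eta,a(f)]$ to
$(\varphi(w)-\varphi(z))^{n+3}\xi(w)g(z)$. The component of this map in $\Vect(X)$ has total order at most $n+1$, so
it gives zero. The integrand of the central component has total order $n+3$, with leading term
$\eta'''\,d_nf^{(n)}$, where $d_n \neq 0$ is the leading coefficient of $D$. Hence
$a'(g)=(\oint_\gamma g\,\omega')\,C$, where locally
$$\omega'=(-1)^n(n+3)!\,(\varphi')^{n+3}\,\xi\,d_n\,dz \neq 0.$$
This proves (N2), and Theorem~\ref{T:4} applies.

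In case (c), let $A=\C[t_1^{\pm 1},\ldots,t_n^{\pm 1}]$ and let $(x_i)$ be a basis of $\mathfrak{s}$. The fields
$$a(g)=\sum_i x_i\,f_ig+\CT(f_0g)\,C, \qquad f_0,f_i \in A,$$
form a system of fields, which is a free $A$-module. For $y \in \mathfrak{s}$ and $f \in A$, the field
$(yf) \cdot a-f(y \cdot a)$ sends $g$ to $\CT\big(\theta(f)\sum_i(y,x_i)f_i\,g\big)\,C$. If $a$ does not take its values in
$\C C$, then this field is nonzero for suitable $y$ and $f$. So (N2) holds, and Theorem~\ref{T:4} applies again.
Corollary~\ref{C:1} is proved. \qed

\vspace{.2in}

\end{document}
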